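\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{Density of hyperbolicity for piecewise smooth maps of the interval and the two sides of the boundary of chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the hyperbolic maps contain an open and dense subset of the space of piecewise $C^r$ maps of the interval with non-vanishing derivative. This holds for every $1\le r\le\infty$, every number of discontinuities and every choice of orientation of the branches. Away from finitely many stable periodic orbits, a typical piecewise smooth map is therefore an expanding map with holes. For $r\ge2$ we deduce that an open dense set of maps falls into three types: convergence to finitely many periodic orbits, a chaotic repeller of finite type, and robust chaos. The first type is dense in the interior of the set of maps with zero entropy, and in all three almost every orbit is described by one of finitely many physical measures.
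\end{abstract}

\section{Introduction}\label{sect:intro}

A description of the routes to chaos in a class of systems starts from a knowledge of the behaviour which persists under perturbation, since this is what lies on either side of a transition. For smooth maps of the interval the answer is the density of hyperbolicity, proved by Kozlovski, Shen and van Strien \cite{KSS}. Maps with discontinuities have a richer bifurcation theory. They can become chaotic through the heteroclinic transition of circle maps \cite{MT} or through an anharmonic cascade \cite{G}, and their chaotic attractors can persist on open sets, a property known as robust chaos \cite{BYG}.

Glendinning and Hege \cite{GH} describe the boundary of chaos for maps with two monotonic branches by working with plateau maps, or equivalently with expanding maps with holes. These models realize every kneading invariant, but they cannot show which kneading invariants are robust among piecewise smooth maps. A piecewise smooth map may expand in some places and contract in others, and then it can have aperiodic invariant sets which do not expand at all. Examples include irrational rotations, the Cantor attractors of circle maps with a gap, interval translation maps of infinite type \cite{DSS}, and generalized interval exchanges, which may have flips or wandering intervals \cite{CG}. If behaviour of this kind occurred throughout an open set of maps then the expanding models would miss a whole region of parameter space.

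In this paper we show that there is no such region. We consider all piecewise $C^r$ maps of the interval whose derivative does not vanish, with any number of branches of any orientation. Our main result, Theorem~\ref{thm:main}, is that \emph{for every $1\le r\le\infty$ an open and dense set of these maps is hyperbolic}: there are finitely many stable periodic orbits, and the map is uniformly expanding outside a neighbourhood of them. It follows that a map whose entropy is robustly zero can be approximated by maps with finitely many periodic orbits (Corollary~\ref{cor:zero}). It also follows that the finiteness of attractors conjectured by Palis \cite{Pal} holds on an open dense subset of this class (Theorem~\ref{thm:three}).

The closest earlier results concern maps with some additional monotonicity or a restriction on the slopes. Martens and de Melo \cite[Proposition 1.11]{MdM} prove density of hyperbolicity for Lorenz maps, which have two increasing branches. Raising the graph of such a map moves all orbits in the same direction, and they point out the analogy with Peixoto's theorem for flows on orientable surfaces \cite{Pei}. Berry and Mestel \cite{BM} treat wandering intervals for Lorenz maps with bounded nonlinearity. Nogueira, Pires and Rosales \cite{NPR} show that piecewise contractions are asymptotically periodic for almost every position of the discontinuities, and Drach, Staresinic and van Strien \cite{DSS} show that finite type is topologically prevalent among interval translation maps. We know of no earlier result which allows expansion, contraction and decreasing branches together. Decreasing branches are a serious obstacle when $r\ge2$, because the effects of successive passages through the support of a perturbation can cancel. The same difficulty arises in the $C^r$ closing problem on non-orientable surfaces.

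Our proof uses the freedom, exploited in \cite{NPR}, to move a discontinuity while keeping the branches fixed. This is a small perturbation in every $C^r$ topology, although its effect on the return map to a small interval is of order one. There are two main steps. The first is a closing lemma, which lets us arrange that at each discontinuity \emph{one} of the two one-sided orbits is asymptotically periodic. The second shows that one side is enough. Whatever the other orbits do, either the map is already hyperbolic or a small motion of the discontinuities creates a stable periodic orbit which attracts one of them. The only substantial result used without proof in these steps is a theorem of Ma\~n\'e \cite{Ma}. The maps $x\mapsto\mu\pm x^2$ which motivate \cite{GH} have zero derivative at the discontinuity and are not covered.

In section~\ref{sect:basic} we define the classes of maps and recall the standard facts that we need. Section~\ref{sect:tools} introduces two local constructions, ladders and loops. The expansion theorem is proved in section~\ref{sect:exp} and the closing lemma in section~\ref{sect:closing}, and they are combined in section~\ref{sect:main}. In section~\ref{sect:sides} we describe the typical dynamics on the two sides of the boundary of chaos, and section~\ref{sect:disc} is a short discussion of what remains open.

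\section{Basic definitions}\label{sect:basic}

\begin{definition}
Let $d\ge1$ and $1\le r\le\infty$. A map $f\in\cP^r_d$ is given by a set $\cC\subset(0,1)$ of $d$ \emph{break points}, which divide $[0,1]$ into $d+1$ \emph{laps}, and by a \emph{branch} on each lap. A branch is a $C^r$ map from the closed lap to $[0,1]$ whose derivative is nowhere zero. We require $f(\{0,1\})\subset\{0,1\}$. Two maps are close if their break points are close and corresponding branches, reparametrised affinely by $[0,1]$, are $C^r$ close.
\end{definition}

For $d=1$ these are smooth maps of the classes A, B, C and D of \cite{GH}. The condition at the end points is only a convenience. A map which sends $[0,1]$ into its interior extends to a map of a larger interval which satisfies the condition, so Theorem~\ref{thm:main} also holds without it.

We leave $f$ undefined on $\cC$. A \emph{preimage} of $c$ is a point $x$ with $f^n(x)=c$ for some $n\ge0$. Each break point $c$ has two \emph{sides}, and the orbit of a side is the orbit of the one-sided limit $f(c_-)$ or $f(c_+)$. A \emph{connection} occurs if the orbit of a side reaches $\cC$. Periodic orbits are disjoint from $\cC$ by definition, and a hyperbolic attracting periodic orbit is called a \emph{sink}. We call $f$ \emph{regular} if it has no connections and all its periodic orbits are hyperbolic.

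\begin{definition}
A point is \emph{tame} if its orbit is defined for all time and converges to a hyperbolic periodic orbit. It is \emph{trapped} if this periodic orbit is a sink. A side of $c$ is tame, or trapped, if the corresponding point $f(c_\pm)$ is.
\end{definition}

A tame point which is not trapped lands on a repelling periodic orbit. The closure of the orbit of a tame point consists of tame points and misses $\cC$. It is an open condition on $f$ that a given side is trapped, or that a given open interval contains a tame point.

\begin{definition}\label{def:hyp}
The map $f$ is \emph{hyperbolic} if there is a finite (possibly empty) union $B$ of relatively open intervals, and there are constants $C>0$ and $\lambda>1$, such that every point of $\overline B$ is trapped, $f(\overline B)\subset B$, and
\begin{equation}\label{eq:hyp}
|Df^n(x)|\ge C\lambda^n\quad\textrm{whenever}\quad x,f(x),\dots,f^{n-1}(x)\notin B\cup\cC .
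\end{equation}
\end{definition}

Thus a hyperbolic map has finitely many sinks and is an expanding open map with hole $B$. The sides need not be trapped, so piecewise expanding maps are included.

\begin{lemma}\label{lem:open}
If $f$ is hyperbolic and has no connections then all maps close to $f$ in $\cP^1_d$ are hyperbolic.
\end{lemma}

\emph{Proof:} The two conditions on $\overline B$ persist by compactness. Choose $n$ with $C\lambda^n>2$. It is enough to show that if $g$ is close to $f$ then $|Dg^n(x)|>2$ whenever $x,\dots,g^n(x)$ are defined and miss $B$. If this fails for a sequence $g\to f$, pass to a subsequence on which the orbit segments use the same branches and converge to points $x_0,\dots,x_n\notin B$. Then $x_0,\dots,x_{n-1}\notin\overline B$. At most one $x_j$ is a break point, since $f$ has no connections, so there are orbits of $f$ starting arbitrarily close to $x_0$ which use the same $n$ branches. Their derivatives contradict (\ref{eq:hyp}).
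\done

A \emph{homterval} is an open interval on which all iterates of $f$ are defined. For regular $f$ we call a homterval \emph{wandering} if it contains no tame point. The iterates of a wandering interval are pairwise disjoint. Indeed, if $f^i(W)$ meets $f^{i+n}(W)$ then $\bigcup_k f^{i+kn}(W)$ is an interval which $f^n$ maps monotonically into itself. Its orbits are then asymptotically periodic, and the limiting cycles miss $\cC$ because there are no connections. A hyperbolic map has no wandering intervals, by (\ref{eq:hyp}).

If $r\ge2$, let $\log K$ be the sum of the variations of $\log|f'|$ on the laps. We shall use Denjoy's estimate: if the intervals $V,\dots,f^{n-1}(V)$ are pairwise disjoint and miss $\cC$ then
\begin{equation}\label{eq:dist}
|Df^n(x)|\le K|Df^n(y)|\quad\textrm{for all }x,y\in V.
\end{equation}

\begin{theorem}[Ma\~n\'e \cite{Ma}, see also {\cite[section III.5]{dMvS}}]\label{thm:mane}
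Let $h$ be a $C^2$ map of a compact interval and let $N$ be an open set containing its critical points. Suppose that all periodic orbits which miss $N$ are hyperbolic. Then only finitely many of them are sinks, and for each neighbourhood $B$ of these sinks there are $C>0$ and $\lambda>1$ such that $|Dh^n(x)|\ge C\lambda^n$ whenever $x,\dots,h^{n-1}(x)\notin N\cup B$.
\end{theorem}

\begin{corollary}\label{cor:mane}
Let $f\in\cP_d^2$ be regular and let $N$ be a union of open intervals, one adjacent to each break point. Then the conclusions of Theorem~\ref{thm:mane} hold for $f$, and every wandering interval has an iterate which meets $N$.
\end{corollary}

\emph{Proof:} Redefine $f$ on $N$ to obtain a $C^2$ map $h$. A periodic orbit of $h$ which misses $N$ is a periodic orbit of $f$, as there are no connections. If $B$ consists of trapped points then the iterates of a wandering interval miss $B$, and they would grow exponentially if they also missed $N$.
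\done

From now until the end of section~\ref{sect:main} the branches are $C^\infty$ and all the values $f(c_\pm)$ lie in $(0,1)$. Each branch is supplied with a $C^\infty$ extension, with non-vanishing derivative, a little way beyond the break points at the ends of its lap. To \emph{move a break point} is to change its position while keeping the extended branches. Fixing the domains of the extensions, let $\cF$ be the space of all choices of extended branches and break points. It is an open subset of an affine Fr\'echet space, and it maps continuously to $\cP_d^r$ for every $r$.

The definitions and arguments below are symmetric under the exchange of left and right at any one break point. We write them for one choice only.

\section{Ladders and loops}\label{sect:tools}

A tame side provides tame points at every scale near its break point.

\begin{definition}
A \emph{ladder} of ratio $L>1$ on the left side of $c$ is an increasing sequence of tame points $a^k\to c$, called \emph{rungs}, such that $c-a^k\le L(c-a^{k+1})$ and such that the set of all points $f^n(a^k)$ with $n\ge1$ is bounded away from $\cC$.
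\end{definition}

A trapped side clearly has ladders of every ratio. Suppose that the left side of $c$ is tame but not trapped. Then an iterate $f^m$ maps a short interval $(c-\rho,c)$ onto an interval $Q_c$, one end of which is a repelling periodic point $p$, of period $q$ say. Take $\rho$ so small that the local inverse of $f^{2q}$ at $p$ contracts $Q_c$ into itself, and that all the intermediate images stay away from $\cC$. Composing powers of this local inverse with $f^{-m}$ gives inverse branches
\begin{equation}\label{eq:psi}
\psi_k:Q_c\to(c-\rho_k,c),\qquad k\ge0,
\end{equation}
of iterates of $f$. They have uniformly bounded distortion, and $\rho_k\to0$ with $\rho_k/\rho_{k+1}$ bounded.

\begin{lemma}\label{lem:ladder}
(i) If $Q_c$ contains a tame point then the left side of $c$ has a ladder. If tame points are dense in $Q_c$ then it has ladders of every ratio $L>1$.

(ii) If $f$ is regular and a tame side is chosen at every break point then each chosen side has a ladder.
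\end{lemma}

\emph{Proof:} (i) Take as rungs the points of $\bigcup_k\psi_k(E)$, where $E\subset Q_c$ is a finite set of tame points. Their forward orbits consist of points close to the orbit of the side, together with the orbits of $E$. If $E$ is sufficiently dense in a fundamental domain of $f^{2q}$ then the ratio is close to one, by bounded distortion.

(ii) Suppose that $Q_c$ contains no tame point. It is not wandering, because $f^{2q}(Q_c)$ meets $Q_c$, so it contains a preimage of a break point $c'$. A neighbourhood of $c'$ then contains no tame point, so the chosen side of $c'$ is not trapped. By (\ref{eq:psi}), an open interval with closure in $Q_c$ is mapped onto $Q_{c'}$ by an iterate of $f$. Hence $Q_{c'}$ contains no tame point either. Repeating the argument until a break point $c''$ recurs, we find an open interval with closure in $Q_{c''}$ which is mapped onto $Q_{c''}$. It contains a periodic point, which is tame, and this is a contradiction.
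\done

The second construction describes a cycle of intervals which would be invariant if the break points were moved.

\begin{definition}\label{def:loop}
Let $c_1,\dots,c_k$ be distinct break points, indexed modulo $k$, whose right sides are not tame, and let $F_i$ be the extended branch on the right of $c_i$. A \emph{loop} through these points consists of integers $n_i\ge0$ and disjoint intervals $[a_i,b_i)$ in the domains of the $F_i$, with $a_i<c_i\le b_i$ and containing no break point other than $c_i$, such that
\begin{itemize}
\item[(i)] for $0\le n<n_i$ the interval $f^n(F_i([a_i,b_i)))$ misses $\cC$ and all the intervals $[a_l,c_l]$;
\item[(ii)] $G_i=f^{n_i}\circ F_i$ maps $[a_i,b_i)$ into $(a_{i+1},b_{i+1})$.
\end{itemize}
The \emph{size} of the loop is $\max_i(c_i-a_i)$.
\end{definition}

\begin{lemma}\label{lem:loop}
Suppose that $f$ has no connections and has a loop, and fix $i$. Then we can move each $c_l$ to a point of $(a_l,c_l)$, and compose the resulting map with a diffeomorphism arbitrarily $C^\infty$ close to the identity, so that the right side of the $i$th break point becomes trapped. The orbit of this side passes through all the intervals $[a_l,b_l]$ infinitely often.
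\end{lemma}

\emph{Proof:} Take $i=1$ and let $G=(G_k\circ\dots\circ G_1)^2$, extended continuously to $[a_1,b_1]$. This map is increasing and $G(a_1)>a_1$, so the $G$-orbits of all points of $[a_1,G(a_1)]$ increase to a fixed point $p$. By (ii), the cycle of $p$ under the maps $G_l$ either lies in the open intervals $(a_l,b_l)$ or consists of the points $b_l$. In the second case it uses the branches of $f$ only on their closed laps. As there are no connections, it is then part of a periodic orbit of $f$.

In both cases the successive images of $[a_1,G(a_1)]$ under $G_1,G_2,\dots$ are bounded away from the points $a_l$. Move each $c_l$ to a point $a_l'>a_l$ which is to the left of all the images in $(a_l,b_l)$, with $a_1'<G(a_1)$. By (i) the intermediate iterates are unaffected. So for the new map the orbit of the right side of $a_1'$ follows the loop for ever, and it converges to a periodic orbit which misses the break points and has multiplier of modulus at most one.

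If the modulus is one, compose with a diffeomorphism which is supported near $p$, fixes $p$, has derivative less than one there, and moves nearby points towards $p$. The periodic orbit becomes a sink. By monotonicity the orbit of the side is only brought closer to it.
\done

\section{Expansion when every break point has a tame side}\label{sect:exp}

In this section we prove the following result. Nothing is assumed about the recurrence of the second side of each break point.

\begin{theorem}\label{thm:exp}
Suppose that $f$ is regular, that every break point has a tame side, and that no lap is a wandering interval. Then either $f$ is hyperbolic or $f$ has loops of arbitrarily small size.
\end{theorem}

Choose a tame side at each break point $c_i$ and write it as the left side. By Lemma~\ref{lem:ladder} these sides have ladders, of a common ratio $L$. Let $F_i$ be the extended branch on the right of $c_i$, and choose $\Lambda$ so that the derivatives of all the extended branches have modulus between $\Lambda^{-1}$ and $\Lambda$. Every lap contains a tame point, since it is either a homterval which is not wandering or it contains a preimage of a break point, and hence preimages of rungs.

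Choose a rung $a_i$ on each ladder, let $\delta_i=c_i-a_i$, and define a hole
\[
N=\bigcup_i\,(a_i,c_i).
\]
Let $A$ be the set of tame points whose orbits miss $N$, and let $X$ be its closure. The components of $[0,1]\setminus X$ will be called \emph{gaps}. We only consider holes so small that $F_i$ is defined on $[a_i,c_i]$, and that $A$ contains $0$ and $1$, a point of each lap, the images of all the rungs, and those values $f(c_{i+})$ which are tame. In particular $a_i\in A$, so the gap containing $(a_i,c_i)$ has the form
\[
J_i=(a_i,b_i),\qquad b_i\ge c_i ,
\]
and its closure contains no other break point. The union of the $J_i$ plays the role of a nice set in the sense of Martens \cite{Mar}.

The branch $F_i$ sends the two sides of $c_i$ to the two sides of $f(c_{i+})$. Let $u_i\ge0$ be the distance from $f(c_{i+})$ to $X$, measured in the direction of $F_i((a_i,c_i))$. It says how far the branch can be extended before its image meets $X$. If $b_i=c_i$, or if the right side of $c_i$ is tame, then $f(c_{i+})\in X$ and $u_i=0$.

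\begin{lemma}\label{lem:gaps}
(i) Every gap other than the $J_i$ is mapped diffeomorphically onto a gap.

(ii) Every gap is mapped onto some $J_j$ by an iterate $f^n$, $n\ge0$, and the first such iterate satisfies (\ref{eq:dist}).

(iii) If $b_i>c_i$ then $f((c_i,b_i))$ lies in a gap $U_i$, and $|U_i|=|f((c_i,b_i))|+u_i$.
\end{lemma}

\emph{Proof:} If $x\notin N\cup\cC$ then $x\in A$ if and only if $f(x)\in A$. Hence $f(X\setminus\cC)\subset X$, and an open interval which misses $X\cup N\cup\cC$ is mapped into a gap. This proves (iii). A gap $V$ other than the $J_i$ misses $N\cup\cC$. Its end points are not break points, because $c_i$ can lie in $X$ only if $A$ accumulates on it from the right. So they are mapped into $X$, which proves (i).

A gap which never lands on a $J_j$ is a homterval whose iterates miss $N$. It contains no tame point, since such a point would be in $A$. This contradicts Corollary~\ref{cor:mane}. The iterates before the first landing are distinct gaps, so (\ref{eq:dist}) applies.
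\done

We would like to have arbitrarily small holes for which $u_i$ is at most a fixed multiple of $\delta_i$ for every $i$. The difficulty is that shrinking the hole at one break point changes all the gaps. However, the change is monotonic: as $N$ shrinks $X$ grows, and no $u_i$ can increase. We therefore start from any small hole and shrink it in stages by the following rule.
\begin{quote}
At each stage, for every $i$ with $u_i\le2\Lambda\delta_i$, replace $a_i$ by the next rung. Leave the other $a_i$ unchanged.
\end{quote}
Let $S$ be the set of indices for which $a_i$ is changed only finitely often. At all sufficiently late stages
\begin{equation}\label{eq:rule}
u_i>2\Lambda\delta_i\quad(i\in S),\qquad\qquad u_i\le2\Lambda L\delta_i\quad(i\notin S).
\end{equation}
The second inequality holds immediately after a change of $a_i$, and it continues to hold until the next change by monotonicity. If $i\notin S$ then $\delta_i\to0$.

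Let $A^*$ be the union of the sets $A$ over all stages and let $X^*$ be its closure. Thus $A^*$ is the set of tame points whose orbits miss the final intervals $(a_i,c_i)$, $i\in S$. Call the components of $[0,1]\setminus X^*$ \emph{limit gaps}. Each is the interior of a decreasing intersection of gaps. For $l\in S$ let $J_l^*=(a_l,b_l^*)$ be the limit gap containing $(a_l,c_l)$.

\begin{lemma}\label{lem:limit}
Every limit gap other than the $J_l^*$ is mapped diffeomorphically onto a limit gap, and every limit gap eventually lands on some $J_l^*$ with $l\in S$.
\end{lemma}

\emph{Proof:} If $j\notin S$ then $X^*$ contains all the late rungs at $c_j$, and so it contains $c_j$. It also contains $f(c_{j+})$, since $u_j\to0$. The first statement now follows as in Lemma~\ref{lem:gaps}(i). The only new possibility is a limit gap with left end point $c_j$, $j\notin S$, and we have just seen that this end point is mapped into $X^*$.

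Suppose that a limit gap $W$ never lands on a $J_l^*$. Then it is a wandering interval, and its iterates are pairwise disjoint. We let the stage tend to infinity, and say that one interval \emph{fills} a larger one if the ratio of their lengths tends to one. The interval $W$ fills the gap which contains it. By Lemma~\ref{lem:gaps}(ii), an iterate $W'$ of $W$ fills some $J_j$. Here $W'$ and $j$ may depend on the stage.

At late stages $j\notin S$, because for $j\in S$ the interval $J_j$ converges to $J_j^*$, which is disjoint from $W'$. So $W'$ contains neither $c_j$ nor any of the rungs in $(a_j,c_j)$. If it were to the left of $c_j$ it would have length at most $(1-L^{-1})\delta_j$ and could not fill $J_j$. Hence $W'\subset(c_j,b_j)$ and $\delta_j/|J_j|\to0$. By (\ref{eq:rule}), $u_j/|J_j|\to0$. Lemma~\ref{lem:gaps}(iii) then shows that $f(W')$ fills the gap $U_j$.

We can now repeat the argument, starting from $f(W')$. After $d+1$ steps we have two different iterates of $W$, each occupying more than half of the same interval $J_j$. This contradicts their disjointness.
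\done

\begin{lemma}\label{lem:Sloop}
If $S$ is not empty then $f$ has a loop whose size is at most the largest initial value of $\delta_i$.
\end{lemma}

\emph{Proof:} Let $i\in S$. The right side of $c_i$ is not tame, since $u_i>0$. As $|F_i([a_i,c_i])|\le\Lambda\delta_i$, the first inequality in (\ref{eq:rule}) shows that $F_i([a_i,b_i^*))$ lies in a limit gap. By Lemma~\ref{lem:limit} there is a first time at which this limit gap lands on some $J^*_{l(i)}$, $l(i)\in S$. Before then its iterates miss $\cC$ and the intervals $[a_l,c_l]$, $l\in S$. Any cycle of the map $i\mapsto l(i)$ gives a loop.
\done

\emph{Proof of Theorem~\ref{thm:exp}:} Suppose that $f$ does not have arbitrarily small loops. Starting from a small enough hole, Lemma~\ref{lem:Sloop} gives $S=\emptyset$. By Lemma~\ref{lem:limit} there are no limit gaps, so tame points are dense. Put
\[
\theta=(3K\Lambda^2L)^{-1},\qquad \eta=\theta^d/(2K^2\Lambda^2).
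\]
By Lemma~\ref{lem:ladder}(i) each chosen side has a second ladder, of ratio $1+\eta$. Fix a stage so late that (\ref{eq:rule}) holds, that the images of the rungs of the second ladders lie in $A$, and that each $a_i$ is to the right of the first rung of the second ladder at $c_i$.

Let $R$ be the first return map to $J=\bigcup_i J_i$. If $x\in J_i$ and $R^m(x)\in J_j$, define the rescaled derivative
\[
\|DR^m(x)\|=|DR^m(x)|\,|J_i|/|J_j| ,
\]
which satisfies the chain rule. If $x\in J_i$ returns to $J$ then $f(x)$ lies in a gap $V$, and Lemma~\ref{lem:gaps}(ii) gives $\|DR(x)\|\ge|J_i|/(K\Lambda|V|)$. If $x>c_i$ then $V=U_i$, and $|U_i|\le3\Lambda L|J_i|$ by (\ref{eq:rule}). If $x<c_i$ then $V$ lies between the images of consecutive rungs of the second ladder, so $|V|\le\Lambda\eta(c_i-x)$. Thus
\begin{equation}\label{eq:step}
\|DR(x)\|\ge\theta\quad(x>c_i),\qquad\quad
\|DR(x)\|\ge\frac{|J_i|}{K\Lambda^2\eta\,(c_i-x)}\quad(x<c_i).
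\end{equation}

Now let $y_0\in J$ and $y_n=R^n(y_0)$, and suppose that $y_m\in(a_j,c_j)$ is the first of these points in $N$. We claim that
\begin{equation}\label{eq:run}
\|DR^m(y_0)\|\ge\frac{\theta^d}{K}\,\frac{c_j-y_m}{|J_j|}.
\end{equation}
If $m\le d$ this follows from (\ref{eq:step}), so assume that $m>d$. By Lemma~\ref{lem:gaps}, $R$ is a single diffeomorphism on each interval $(c_i,b_i)$. For $n<m$ the component of $J$ containing $y_{n+1}$ is therefore determined by the component containing $y_n$. Hence there is $p$ with $1\le p\le d$ such that $y_{n-p}$ and $y_n$ are in the same component for $d\le n\le m$.

For $d\le n<m$ the interval between $y_{n-p}$ and $y_n$ lies in some $(c_i,b_i)$, and $R$ maps it onto the interval between $y_{n+1-p}$ and $y_{n+1}$. The last of these intervals contains $(y_m,c_j)$, because $y_{m-p}>c_j$. So there is an interval in $J$, with end point $y_d$, which $R^{m-d}$ maps onto $(y_m,c_j)$. Its iterates under $f$ miss $N$ until the last one, which lies in $N$, and so they are pairwise disjoint. By (\ref{eq:dist}), $\|DR^{m-d}(y_d)\|\ge(c_j-y_m)/(K|J_j|)$. Using (\ref{eq:step}) for the first $d$ returns gives (\ref{eq:run}).

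Call the segment of $f$-orbit from $y_0$ to $y_{m+1}$ a \emph{block}. By (\ref{eq:step}), (\ref{eq:run}) and the choice of $\eta$, the rescaled derivative along every block is at least $2$.

Finally, let $B$ be a small neighbourhood of the finitely many sinks which miss $N$, with $\overline B$ trapped and $f(\overline B)\subset B$. An orbit segment which misses $B\cup\cC$ consists of an initial piece outside $J$, a sequence of blocks, and a final incomplete block. At most one step of each piece starts in $N$. By Corollary~\ref{cor:mane} there are $C'>0$ and $\lambda>1$ such that the derivative along a piece of length $n$, and the rescaled derivative along a block of length $n$, is at least $C'\lambda^n$. Choose $\lambda_1\in(1,\lambda)$ with $\lambda_1^n\le\max(2,C'\lambda^n)$ for all $n$. Multiplying the estimates for the pieces gives (\ref{eq:hyp}) with rate $\lambda_1$.
\done

\section{A closing lemma}\label{sect:closing}

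We now need to create tame sides. This is done one break point at a time, so the perturbations must preserve the tame sides already obtained.

Every non-empty open subset of $\cF$ contains a non-empty open set $\cU$ such that
\begin{equation}\label{eq:U}
\textrm{all maps in $\cU$ have the same set of trapped sides.}
\end{equation}
To see this take a small neighbourhood of a map with the largest possible number of trapped sides. By Lemma~\ref{lem:loop}, a map in $\cU$ with no connections does not have arbitrarily small loops.

Fix such a set $\cU$, a map $f_0\in\cU$, and a (possibly empty) set $T$ of break points of $f_0$, each with a chosen tame side. The other break points are called \emph{free}. Those chosen sides which are not trapped have finite orbits. Consider the maps in $\cF$ which have the points of $T$ as break points and take the same values as $f_0$ at these sides and on their orbits. Let $M\subset\cU$ be an open neighbourhood of $f_0$ in this affine subspace, so small that the chosen sides remain tame and their orbits stay away from the free break points. The free break points can be moved within $M$, and $M$ is a Baire space.

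\begin{lemma}\label{lem:KS}
The regular maps are residual in $M$.
\end{lemma}

\emph{Proof:} This is the usual Kupka--Smale argument. A side with a connection is not a chosen side, and the connection is broken by changing the branch near that side. By induction on $n$, the absence of connections of length at most $n$ is an open and dense condition. When it holds, the periodic orbits of period at most $n$ are bounded away from $\cC$, and their hyperbolicity is an open condition. The periodic orbits on which the values are prescribed are hyperbolic already or, in the case of the end points, can be made so by changing the derivative. Near any other periodic orbit the values can be varied freely, and density follows from transversality.
\done

\begin{lemma}\label{lem:nowander}
Let $g\in M$ be regular. Then the iterates of every wandering interval of $g$ come arbitrarily close to a free break point. If there are no free break points then $g$ is hyperbolic.
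\end{lemma}

\emph{Proof:} Suppose that the iterates of a wandering interval stay away from the free break points. Surround each free break point by a small interval which misses these iterates. By avoiding a countable set at each choice, we may assume that the orbits of the end points of these intervals never reach $\cC$ or such an end point, and that no end point lies on the orbit of a side. Replace $g$ on each of the intervals by an affine contraction of the interval into its own interior. If a lap of the resulting map is wandering, replace the branch on that lap in the same way. The old image of the lap is still wandering. Repeat this until no lap is wandering.

We obtain a regular map $\hat g$ which has a wandering interval. Its break points are the points of $T$ and the new end points, and each has a tame side. Across the new end points we extend the old branches using $g$ itself. By Theorem~\ref{thm:exp}, $\hat g$ has arbitrarily small loops. The new branches have trapped sides and send every point towards a new sink, so they play no part in a small loop.

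Suppose that a small loop passes through some $c\in T$. The corresponding side of $c$ is not tame for $\hat g$, so it is not trapped for $g$. Apply Lemma~\ref{lem:loop} to $\hat g$ and this side. The resulting trapped orbit does not use the new branches. It is therefore also an orbit of the map obtained from $g$ by the same motion of the points of $T$ and the same small diffeomorphism. This contradicts (\ref{eq:U}).

Suppose instead that the loop passes only through new end points. Then the maps $G_i$ of Definition~\ref{def:loop} are iterates of $g$, so an iterate of $g$ maps $(a_1,b_1)$ monotonically into itself. The point $c_1\in(a_1,b_1]$, whose $g$-orbit is defined for all time, is therefore tame for $g$. Hence its right side is tame for $\hat g$, contrary to the definition of a loop. This proves the first statement.

If there are no free break points then $g$ has no wandering intervals, and Theorem~\ref{thm:exp} applies to $g$ itself. Small loops are excluded by (\ref{eq:U}), so $g$ is hyperbolic.
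\done

The next result is the closing lemma. Its proof treats the two kinds of close return differently. A return which reverses orientation can be closed by moving break points. If there are no such returns then all passages through a local perturbation push in the same direction, as in Peixoto's argument.

\begin{proposition}\label{prop:closing}
For a residual set of maps in $M$ the tame points are dense in $[0,1]$.
\end{proposition}

\emph{Proof:} It is an open condition that a given open interval contains a tame point, so it is enough to prove that this condition is dense. For $E\subset T$, call an open interval $V$ \emph{$E$-barren} on a non-empty open set $M'\subset M$ if, for every map in $M'$, $V$ contains no tame point and no preimage of a point of $E$. We suppose that some interval is $\emptyset$-barren and derive a contradiction. A barren interval contains no eventually periodic point, because a periodic orbit can be made hyperbolic by changing the derivative at one of its points.

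\medskip
\emph{Step 1: there is a $T$-barren neighbourhood of a free break point.} Take $E$ maximal such that some $V$ is $E$-barren on some $M'$, and suppose that $c\in T\setminus E$. By maximality, $V$ contains a preimage of $c$ for some map in $M'$. So after shrinking $M'$, a neighbourhood of $c$ is $E$-barren. The chosen side of $c$ is therefore not trapped. Shrinking $M'$ again we may use the same interval $Q_c$ for all maps in $M'$, and $Q_c$ is $E$-barren by (\ref{eq:psi}).

If $Q_c$ contained a preimage of $c$ for some map in $M'$, a subinterval $Q'\subset Q_c$ would be mapped onto a neighbourhood of $c$. For large $k$ the interval $\psi_k(Q')$ would be mapped over its own closure, giving periodic points arbitrarily close to $c$. This is impossible, so $Q_c$ is $(E\cup\{c\})$-barren, contrary to maximality. Hence $E=T$.

Take a regular map in $M'$. Either $V$ contains a preimage of a free break point or $V$ is wandering. In the second case Lemma~\ref{lem:nowander} gives a finite orbit segment which starts in $V$ and ends arbitrarily close to a free break point. Move this break point until it first meets the segment. In both cases $V$ contains a preimage of a free break point $c_0$ for some map in $M'$. After shrinking $M'$ we may therefore replace $V$ by a $T$-barren interval which contains $c_0$ for all maps in $M'$.

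\medskip
\emph{Step 2: a longest chain of connections.} A \emph{chain} is a sequence $c_0,c_1,\dots,c_k$, $k\ge0$, of distinct free break points such that the orbit of the right side of $c_{j-1}$ ends at $c_j$. Choose $f\in M'$ with a chain starting at $c_0$ which is as long as possible.

Consider any map $g\in M'$ with the same chain, and let $y=g(c_{k+})$. If the break points of the chain are moved slightly to the left, the old position of $c_0$ becomes an ordinary point of $V$ whose orbit follows the chain to $y$. Since $V$ is barren, $y$ is not tame and is not a preimage of a point of $T$. It is not a preimage of a point of the chain, as this would give an eventually periodic point in $V$. Nor is it a preimage of another free break point, because the chain is longest. In summary,
\begin{equation}\label{eq:never}
\textrm{$y$ is not tame, and its orbit never reaches a break point.}
\end{equation}

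Let $g$ range over a small convex neighbourhood of $f$ in $M$, and let $y$ range over a small interval $Y$ around $y_0=f(c_{k+})$. By moving first $c_k$, then $c_{k-1}$ and so on, we obtain from $g$ a map $g_y\in M'$ with the same chain as $f$ and with $g_y(c_{k+})=y$. The new positions $c_j(g,y)$ depend continuously on $g$ and are strictly monotonic in $y$. Put $x_n(g,y)=g_y^n(y)$. By (\ref{eq:never}) and connectedness, the sequence of branches used by this orbit does not depend on $(g,y)$. In particular $x_n$ is a smooth, strictly monotonic function of $y$.

\medskip
\emph{Step 3: the orbit stays away from the free break points.} We claim that there is $\kappa>0$ such that, for all $(g,y)$ close enough to $(f,y_0)$ and all $n$, the distance from $x_n(g,y)$ to the free break points of $g_y$ is at least $\kappa$. For a free break point which is not in the chain this is immediate. Moving it does not change $x_n$, and by (\ref{eq:never}) it cannot be moved onto $x_n$.

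Consider a point $c_j$ of the chain. Let $O$ be an open interval around $c_j(f,y_0)$ which is contained in $c_j(g,Y)$ for all $g$ close to $f$. Take $O$ so small that its closure misses $y_0$, the other points of the orbit segments forming the chain, and the orbits of the chosen sides. For $g$ close to $f$ we have
\begin{equation}\label{eq:orient}
x_n(g,y)\in O\quad\Longrightarrow\quad \partial_yx_n\textrm{ and }\partial_yc_j\textrm{ have the same sign.}
\end{equation}
Indeed, there is $y'\in Y$ with $c_j(g,y')=x_n(g,y)$. If the signs were opposite then $x_n-c_j$ would change sign between $y$ and $y'$, contrary to (\ref{eq:never}).

Let $\xi\ge0$ be a smooth function, supported in $O$ and equal to one near $c_j(f,y_0)$, and let $\phi_t$ be the flow of $\dot x=\xi(x)$. Replace $g$ by $\phi_t\circ g$, which lies in $M$ for small $|t|$, and keep $y$ fixed. The position of $c_j$ does not depend on $t$, since the part of the chain from $c_j$ to $y$ does not return to $O$. By the chain rule,
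\[
\partial_tx_n=\sum_{i=1}^n\xi(x_i)\,\frac{\partial_yx_n}{\partial_yx_i}.
\]
If $x_n\in O$ then every term is non-negative by (\ref{eq:orient}), so $\partial_tx_n\ge\xi(x_n)$. Thus $x_n$ moves with speed at least one while it is close to $c_j$. If $|x_n-c_j|<\kappa$ at $t=0$, with $\kappa$ small and independent of $n$, $g$ and $y$, then $x_n=c_j$ for some $|t|<\kappa$. This contradicts (\ref{eq:never}) and proves the claim.

\medskip
\emph{Step 4: conclusion.} If $(g,y)$ is close enough to $(f,y_0)$ then corresponding break points of $g$ and $g_y$ differ by less than $\kappa/2$. Hence $x_n(g,y)$ is also the orbit of $y$ under $g$. Take $g$ regular, by Lemma~\ref{lem:KS}. By (\ref{eq:never}), a small interval around $y_0$ is a wandering interval of $g$, and its iterates stay at distance at least $\kappa/2$ from the free break points. This contradicts Lemma~\ref{lem:nowander}.
\done

\section{Density of hyperbolicity}\label{sect:main}

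We can now prove the main result.

\begin{theorem}\label{thm:main}
For every $d\ge1$ and every $1\le r\le\infty$, the hyperbolic maps contain an open and dense subset of $\cP^r_d$.
\end{theorem}

\emph{Proof:} By Lemma~\ref{lem:open} it is enough to find a regular hyperbolic map in any given non-empty open subset of $\cP_d^r$. This open set contains a map with $C^\infty$ branches whose values $f(c_\pm)$ lie in $(0,1)$. Extend the branches, and choose an open set $\cU\subset\cF$ which satisfies (\ref{eq:U}) and whose maps all lie in the given open set.

Choose $f_0\in\cU$ such that the set $T$ of break points with a tame side is as large as possible, and define $M$ as in section~\ref{sect:closing}. By Lemma~\ref{lem:KS} and Proposition~\ref{prop:closing} there is a regular map $g\in M$ whose tame points are dense. If there are no free break points then $g$ is hyperbolic by Lemma~\ref{lem:nowander}. We suppose that there are free break points and obtain a contradiction. By the choice of $T$, none of their sides is tame.

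By Lemma~\ref{lem:ladder}(i) each point of $T$ has a ladder. Choose $\epsilon>0$ so small that the $\epsilon$-neighbourhoods of the free break points are disjoint, and that they miss $T$, the orbits of the chosen sides and the orbits of all the rungs. We also require that moving the break points by at most $\epsilon$, and making a sufficiently small change to the extended branches, gives a map in $\cU$.

Choose tame points within $\epsilon$ of each free break point, one on each side. The union of the closures of their orbits is a compact invariant set of tame points which misses $\cC$. For each free break point $c_i$ let $(a_i,b_i)$ be the component of its complement which contains $c_i$, and let $H$ be the union of these intervals. Call a tame point an \emph{anchor} if its orbit misses $H$. The points $a_i$ and $b_i$ are anchors, and so are the rungs, which accumulate on every point of $T$.

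Let $F_i$ be the extended branch on the right of $c_i$. The interval $V_i=F_i((a_i,b_i))$ contains no anchor. For if $F_i(x)$ were an anchor, then moving $c_i$ to $x$ would make its right side tame without affecting the chosen sides, contrary to the choice of $T$.

Since $V_i$ contains tame points, there is a first $n_i\ge0$ such that $g^{n_i}(V_i)$ meets $H\cup T$. None of the intervals $V_i,\dots,g^{n_i}(V_i)$ contains an anchor, because its preimage in $V_i$ would be an anchor too. So they contain no point of $T$ and no end point of $H$. Hence $g^{n_i}(V_i)$ is contained in a single component $(a_l,b_l)$ of $H$, with $l=l(i)$.

Change each $F_i$ by an arbitrarily small amount near $a_i$ so that $F_i([a_i,b_i))\subset V_i$. This alters only the extension, not the map $g$. Any cycle of $i\mapsto l(i)$ is now a loop of size at most $\epsilon$. By Lemma~\ref{lem:loop} there is a map in $\cU$ with a trapped side which is not trapped for $g$. This contradicts (\ref{eq:U}).
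\done

\section{The two sides of the boundary of chaos}\label{sect:sides}

The topological entropy $h_{top}(f)$ is the exponential growth rate of the number of laps of $f^n$. The analogue of the survivor set of an open map is the set $\Sigma$ of points whose orbits are defined for all time and which are not trapped.

\begin{theorem}\label{thm:three}
Let $2\le r\le\infty$. There is an open and dense set $\cO\subset\cP_d^r$ of hyperbolic maps, each of which satisfies exactly one of the following.
\begin{itemize}
\item[(i)] There are finitely many periodic orbits, and every orbit which is defined for all time converges to one of them. The set $\Sigma$ is countable and $h_{top}(f)=0$.
\item[(ii)] The set $\Sigma$ is compact and nowhere dense and has positive Hausdorff dimension, $f|_\Sigma$ is conjugate to a subshift of finite type, and $h_{top}(f)>0$.
\item[(iii)] The set $\Sigma$ contains all but countably many points of an interval, $f$ has an absolutely continuous invariant probability measure, and $h_{top}(f)>0$. The same is true of all nearby maps.
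\end{itemize}
In each case there are finitely many ergodic measures, each either carried by a sink or absolutely continuous, such that Lebesgue almost every point is generic for one of them.
\end{theorem}

\emph{Proof:} Let $\cO$ be the set of maps whose values $f(c_\pm)$ lie in $(0,1)$ and which have a neighbourhood consisting of hyperbolic maps with the same trapped sides. It is open, and it is dense by Theorem~\ref{thm:main} and the argument for (\ref{eq:U}). Let $f\in\cO$.

We begin with the last statement. Choose $n$ so that $|Df^n|>2$ outside $f^{-n}(B)$. This set is a finite union of intervals containing $B$. Redefine $f^n$ on it to be piecewise affine, with slopes greater than two and values in $B$. The result is a piecewise $C^2$ expanding map. By \cite{LaY,LiY} such a map has finitely many ergodic absolutely continuous invariant probability measures, and almost every point is generic for one of them. Those which give no mass to $B$ are invariant under $f^n$, and they account for almost every point of $\Sigma$. Averaging their images under $f,\dots,f^n$ gives the required measures.

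Suppose that some side, say the right side of $c$, is not trapped. Then trapped points cannot accumulate on $c$ from the right. Otherwise take a trapped point just to the right of $c$, and let $z$ be the point of its orbit closure which is nearest to $c$ on the right. This point is trapped and its orbit misses $[c,z)$. Moving $c$ to a point just to the left of $z$ makes the right side trapped, contrary to the definition of $\cO$. So some interval $V$ contains no trapped point. By (\ref{eq:hyp}) the laps of $f^n$ in $V$ have images of total length at least $C\lambda^n|V|$, and so $h_{top}(f)\ge\log\lambda$. The previous paragraph provides the measure. The same side is untrapped for all nearby maps, so (iii) holds.

Suppose that all the sides are trapped. Then $\Sigma$ is compact, misses $\cC$, and is the maximal invariant set in a neighbourhood of itself. By (\ref{eq:hyp}) it is expanding and contains no interval. Such a set has a Markov partition by disjoint intervals, so $f|_\Sigma$ is conjugate to a subshift of finite type (see \cite[section III.2]{dMvS}). An orbit which leaves these intervals reaches $B$ in bounded time, so $h_{top}(f)$ is the entropy of the subshift. If this is zero then the subshift has finitely many periodic orbits and all its orbits are eventually periodic, which is (i). If it is positive then $\Sigma$ has positive Hausdorff dimension because $|f'|$ is bounded, which is (ii).
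\done

The following corollary is immediate. Its second statement is the counterpart for piecewise smooth maps of the relation between plateau maps and open maps used in \cite{GH}.

\begin{corollary}\label{cor:zero}
Let $2\le r\le\infty$. In the interior of the set of maps in $\cP^r_d$ with zero entropy, an open and dense set of maps have finitely many periodic orbits, all hyperbolic, to which all infinite orbits converge. On $\cO$, the entropy is positive if and only if $\Sigma$ has positive Hausdorff dimension.
\end{corollary}

\section{Discussion}\label{sect:disc}

We have shown that expanding maps with holes describe an open and dense set of piecewise smooth maps with non-vanishing derivative. Irrational rotations, interval exchanges, wandering intervals and infinite sets of sinks are all confined to a nowhere dense set. So are zero entropy maps with infinitely many periodic orbits, such as the limits of the cascades in \cite{GH}. Every point of the boundary of chaos which is a limit of maps with robustly zero entropy is a limit of maps with finitely many periodic orbits.

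Our results do not classify the points of the boundary of chaos itself, which is nowhere dense and need not consist of hyperbolic maps. To transfer the list of codimension one transitions in \cite{GH} to piecewise smooth maps one would need a version of Theorem~\ref{thm:main} in which the perturbations stay on the boundary, with an exception for saddle-node bifurcations.

The proof depends on being able to move the break points. This does not preserve continuity or injectivity, so it says nothing about density within the subspaces of continuous maps or of generalized interval exchanges. Nor does it preserve a critical point at the discontinuity, and Denjoy's estimate (\ref{eq:dist}) fails in the presence of critical points. It would be interesting to know whether hyperbolicity is dense when interior critical points are allowed as well, since such a result would contain both Theorem~\ref{thm:main} and the theorem of \cite{KSS}.

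\end{document}
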